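# The query complexity of Boolean monotonicity testing is $\tilde\Theta(\sqrt n/\varepsilon)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $\varepsilon<1/2$, an adaptive two-sided $\varepsilon$-tester for monotonicity of $f:\{0,1\}^n\to\{0,1\}$ needs $\Omega(\sqrt n/\log^4 n)$ queries. The best previous bound was $\Omega(n^{1/2-c})$, at a distance $\varepsilon_c$ that tends to $0$ with $c$. More generally, we prove a lower bound of $\Omega(\sqrt n/(\varepsilon\log^4 n))$ for all $\varepsilon\ge 2^{-n/2}$ bounded away from $1/2$. We nearly match it with an adaptive tester making $O(\sqrt n\,\varepsilon^{-1}\log(1/\varepsilon))$ queries. We also determine the non-adaptive complexity up to logarithmic factors.

## 1. Introduction

A function $f:\{0,1\}^n\to\{0,1\}$ is *monotone* if $f(x)\le f(y)$ whenever $x\preceq y$ coordinatewise. It is *$\varepsilon$-far* from monotone if it differs from every monotone function on at least $\varepsilon2^n$ points. An *$\varepsilon$-tester* queries $f$, accepts monotone functions with probability at least $2/3$, and rejects $\varepsilon$-far functions with probability at least $2/3$. Let $Q(n,\varepsilon)$ be the least query complexity of an $\varepsilon$-tester, and $Q_{\rm na}(n,\varepsilon)$ that of a non-adaptive one.

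### 1.1 Previous results

The best upper bounds are $O(n/\varepsilon)$, by Goldreich et al. [GGLRS], and $\tilde O(\sqrt n/\varepsilon^2)$, by Khot, Minzer and Safra [KMS]. Both testers are non-adaptive. Chakrabarty and Seshadhri [CS] gave an adaptive tester with $I\cdot\mathrm{poly}(\varepsilon^{-1}\log n)$ queries for functions of total influence at most $I$.

For a small constant $\varepsilon$, Belovs and Blais [BB] proved $Q=\tilde\Omega(n^{1/4})$. Chen, Waingarten and Xie [CWX] improved this to $Q=\tilde\Omega(n^{1/3})$, and proved $Q_{\rm na}=\tilde\Omega(\sqrt n)$.

The best adaptive lower bound is due to Chen, Chen, Cui, Pires and Stockwell [CCCPS]: for every $c>0$ there is $\varepsilon_c>0$ with $Q(n,\varepsilon_c)=\Omega(n^{1/2-c})$. Their construction with $2\ell$ levels gives the exponent $\frac12-\frac1{4\ell+2}$, at a distance exponentially small in $\ell$. It therefore does not give $n^{1/2-o(1)}$ for any fixed $\varepsilon$. They obtain $\tilde\Omega(\sqrt n)$ for testers restricted to a constant number of adaptive rounds.

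### 1.2 New results

**Theorem 1.** For every $\varepsilon^*\in(0,1/2)$ there is $c>0$ such that, for all sufficiently large $n$ and all $2^{-n/2}\le\varepsilon\le\varepsilon^*$,
$$
Q(n,\varepsilon)\ \ge\ \frac{c\sqrt n}{\varepsilon\log^4 n},
\qquad
Q_{\rm na}(n,\varepsilon)\ \ge\ \frac{c}{\log^4 n}\min\Big\{\frac{\sqrt n}{\varepsilon^2},\frac n\varepsilon\Big\}.
$$

**Theorem 2.** For all $n\ge2$ and $0<\varepsilon\le1/2$, there is an $\varepsilon$-tester with
$$O\Big(\frac{\sqrt n}{\varepsilon}\,\log\min\{1/\varepsilon,\ n\}\Big)$$
queries. It never rejects a monotone function, and it makes its queries in two batches.

In particular, for every fixed $\varepsilon<1/2$,
$$\Omega(\sqrt n/\log^4n)\le Q(n,\varepsilon)\le O(\sqrt n).$$
The threshold $1/2$ cannot be raised, since every function is within distance $1/2$ of a constant.

Throughout the range of Theorem 1, and up to factors polylogarithmic in $n$, we get
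$$Q=\tilde\Theta(\sqrt n/\varepsilon),\qquad Q_{\rm na}=\tilde\Theta\big(\min\{\sqrt n/\varepsilon^2,\ n/\varepsilon\}\big).$$
So adaptivity saves at most a polylogarithmic factor when $\varepsilon$ is constant, but a polynomial factor when $\varepsilon$ is polynomially small. We do not determine the exact logarithmic factors.

### 1.3 Ideas and credit

We use random Talagrand terms and truncation as in [BB], and alternation of terms and clauses as in [CWX]. From [CCCPS] we take the deep tree, the global secret variable, and the plan of bounding the set of coordinates that the tester manages to flip while staying at a common leaf.

In [CCCPS], an input is useful only if it activates exactly one child at every level. This loses a constant factor in distance per level. We avoid the loss with two new ingredients.

1. We allow many active children and evaluate the tree as a NOR formula, with about $e$ active children per node. This is the critical value for games on Poisson Galton–Watson trees (see [HM]). At this value, errors accumulate only linearly in the depth, and dependence on the leaves decays only as the inverse of the depth. Two top levels, modelled on the tribes function of Ben-Or and Linial, restore that dependence.
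2. A query now reaches polynomially many leaves, so the sets of queries reaching different nodes of one level are no longer disjoint. We replace counting along the tree by a packing argument in Hamming space, whose bound does not depend on the number of nodes.

The tester builds on the directed isoperimetric inequality and the notion of persistence from [KMS]. Its new feature is to spend many queries at a point only after observing that $f$ is unstable there.

### 1.4 Notation and standard facts

We write $\mu$ for the uniform measure, $|x|$ for Hamming weight, and $\log$ for $\log_2$. A *$p$-random* set contains each element independently with probability $p$. Put $b_\ell=\ell\bmod2$.

A *slab of half-width $w$* is a set $\Sigma=\{x\in\{0,1\}^n:\big||x|-\kappa\big|\le w\}$, where $w\ge1$ and the centre $\kappa$ are integers and $|\kappa-n/2|\le2\sqrt n$. Define
$$\mathrm{dist}_\Sigma(g)=\min_{g'\text{ monotone}}\mu\{x\in\Sigma:g(x)\ne g'(x)\}.$$
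Comparing with the constants shows that $\mathrm{dist}_\Sigma(g)\le\mu(\Sigma)/2$.

* **(F1)** (Harris's inequality.) Under a product measure, conditioning on an increasing event does not increase the probability of a decreasing event.
* **(F2)** A monotone $f$ satisfies $\sum_i\mathrm{Inf}_i(f)\le\sqrt n$, where $\mathrm{Inf}_i(f)=\Pr_x[f(x)\ne f(x\oplus e_i)]$.
* **(F3)** Every level of the cube has measure at most $1/\sqrt n$. There is an absolute $c_0\in(0,1]$ such that, for large $n$, every slab has $\mu(\Sigma)\ge c_0\min\{1,w/\sqrt n\}$.
* **(F4)** The expected distance from monotone of a uniformly random function on $m$ bits tends to $1/2$ as $m\to\infty$.

For (F4), partition the cube into $\binom m{\lfloor m/2\rfloor}$ chains. This shows that there are at most $(m+2)^{\binom m{\lfloor m/2\rfloor}}=2^{o(2^m)}$ monotone functions. Then apply Hoeffding's inequality and a union bound.

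## 2. A geometric lemma

Let $\Delta>0$, and let $x^1,\dots,x^q\in\{0,1\}^n$ have Hamming weights that pairwise differ by at most $\Delta$.

For nonempty $P\subseteq[q]$, let $\mathrm{Flip}(P)$ be the set of coordinates that are not constant on $\{x^t:t\in P\}$. For $b\in\{0,1\}$ and $t\in P$ with $t\ne\min P$, let
$$\mathrm{New}_b(P,t)=\{i:\ x^t_i\ne b,\text{ and }x^s_i=b\text{ for all }s\in P\text{ with }s<t\}.$$
Call $P$ *$b$-slow* if $|\mathrm{New}_b(P,t)|\le\Delta$ for all such $t$, and *slow* if it is $0$-slow or $1$-slow.

An *alternating chain* is a sequence $P_1\supseteq\dots\supseteq P_H\neq\emptyset$ in which each $P_\ell$ is $b_\ell$-slow.

**Lemma 3.** Suppose $4^{H-1}\ge n\ge2$. The union of $\mathrm{Flip}(P_H)$ over all alternating chains has size at most $26\,q\Delta(1+\log n)$.

*Proof.* Write $d(s,t)$ for the Hamming distance between $x^s$ and $x^t$. Define
$$r(P)=\max_{t\in P}d(\min P,t),\qquad R(a)=\max\{r(P):P\text{ slow},\ \min P=a\}.$$
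Singletons are slow, so $R(a)$ is defined for every $a\in[q]$.

**Step 1: balls contain many queries.** Let $P=\{t_0<\dots<t_k\}$ be $b$-slow, and let $j\ge1$. Among the coordinates where $x^{t_0}$ equals $b$, the point $x^{t_j}$ differs from $x^{t_0}$ in at most $j\Delta$. By the assumption on weights, it differs in at most $j\Delta+\Delta$ of the other coordinates.

Hence $d(t_0,t_j)\le3j\Delta$, and $r(P)\le3k\Delta$. For $0\le r\le r(P)$, the indices $t_0,\dots,t_{\lfloor r/(3\Delta)\rfloor}$ therefore exist and lie within distance $r$ of $t_0$. This proves
$$|\{t:d(a,t)\le r\}|\ge \frac r{3\Delta}\qquad\text{whenever }0\le r\le R(a).\tag{1}$$

**Step 2: a light spanning forest.** Define a graph $G$ on $[q]$ by joining distinct $a,a'$ when
$$d(a,a')\le4\min\{R(a),R(a')\}.$$
Give this edge length $d(a,a')$. Let $U$ be the set of coordinates on which the endpoints of some edge differ. We claim that
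$$|U|\le24\,q\Delta(1+\log n).\tag2$$

Build a minimum spanning forest of $G$ by Kruskal's algorithm. Every coordinate of $U$ changes along some forest edge, so $|U|$ is at most the total length of the forest.

Fix $r=2^j$ with $0\le j\le\log n$, and let $G_{<r}$ consist of the edges shorter than $r$. Call a component of $G_{<r}$ *large* if it contains a vertex $a$ with $R(a)\ge r/4$. The forest edges with length in $[r,2r)$ form a forest on the large components, so their number is at most the number of large components.

Choose a vertex with $R(a)\ge r/4$ in each large component. The chosen vertices are at pairwise distance at least $r$, since otherwise two of them would be adjacent in $G_{<r}$. Their balls of radius $r/4$ are thus disjoint. By (1), there are at most $12q\Delta/r$ large components.

The forest edges with length in $[r,2r)$ therefore have total length at most $24q\Delta$. Summing over $j$ gives (2).

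**Step 3: coordinates flipped in the slow direction.** For $b\in\{0,1\}$, let $W_b$ be the set of coordinates $i$ for which there are a $b$-slow set $P$ and $t\in P$ with $x^{\min P}_i=b\ne x^t_i$. We claim that
$$|W_b\setminus U|\le q\Delta(1+\log n).\tag3$$

For each $i\in W_b\setminus U$, choose such a pair $(P(i),t(i))$ with $t(i)$ as small as possible. Put $a(i)=\min P(i)$ and $j(i)=\lfloor\log d(a(i),t(i))\rfloor$. It suffices to show that at most $\Delta$ coordinates share any given value $(t,j)$ of $(t(i),j(i))$.

Fix one such coordinate $i_0$, and write $P=P(i_0)$ and $a=a(i_0)$. Let $i$ be any coordinate with the same value $(t,j)$. Then $R(a)$ and $R(a(i))$ are at least $2^j$, and
$$d(a,a(i))\le d(a,t)+d(t,a(i))<4\cdot2^j.$$
So $a$ and $a(i)$ are equal or adjacent in $G$. Since $i\notin U$, we get $x^a_i=x_i^{a(i)}=b$.

By the minimality of $t(i)=t$, every $s\in P$ with $s<t$ has $x^s_i=b$. Also $x^t_i\ne b$. Thus $i\in\mathrm{New}_b(P,t)$, a set of size at most $\Delta$. This proves (3).

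**Step 4: there are no other coordinates.** Suppose that some alternating chain has a coordinate $i\in\mathrm{Flip}(P_H)$ outside $U\cup W_0\cup W_1$. Put $s_\ell=\min P_\ell$.

Since $i\in\mathrm{Flip}(P_\ell)$ and $i\notin W_{b_\ell}$, we have $x^{s_\ell}_i=1-b_\ell$ for every $\ell$. So $x^{s_\ell}$ and $x^{s_{\ell+1}}$ differ at $i$. As $i\notin U$, the vertices $s_\ell$ and $s_{\ell+1}$ are distinct and non-adjacent. Using $s_{\ell+1}\in P_\ell$, we obtain
$$r(P_\ell)\ge d(s_\ell,s_{\ell+1})>4\min\{r(P_\ell),r(P_{\ell+1})\}.$$
This forces $r(P_\ell)>4r(P_{\ell+1})$. Since $r(P_H)\ge1$, we get $r(P_1)>4^{H-1}\ge n$, which is impossible.

The lemma now follows from (2) and (3). ∎

## 3. Hard instances on a slab

**Proposition 4.** For every $\delta\in(0,1/4]$ there are $c>0$ and integers $n_0,w_0$ with the following property. For $n\ge n_0$ and every slab $\Sigma$ of half-width $w\ge w_0$, there are random functions $f,g:\{0,1\}^n\to\{0,1\}$ such that:

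1. $f$ is always monotone.
2. With probability at least $0.99$, $\mathrm{dist}_\Sigma(g)\ge(\frac12-\delta)\mu(\Sigma)$.
3. For every algorithm making at most $cn/(w\log^4n)$ queries, all in $\Sigma$, the probabilities of accepting $f$ and $g$ differ by at most $0.01$.

In this section, implied constants and $o(1)$ terms may depend on $\delta$, but not on the slab.

### 3.1 Construction

Let $\gamma=(\delta/300)^2$ and $K=4\ln(1/\gamma)$. By (F4), fix $m$ so that a uniformly random function on $m$ bits has expected distance at least $\frac12-\gamma$ from monotone. Set
$$H=\lceil\log n\rceil,\qquad\eta=\frac{\gamma}{5KH^2},\qquad\rho=1-e^{-\eta/w},$$
$$a_0=\ln2,\qquad a_1=KH,\qquad a_2=\dots=a_H=1,\qquad\lambda_\ell=a_\ell e^{a_{\ell+1}}\quad(0\le\ell<H).$$
In particular, $\lambda_\ell=e$ for $\ell\ge2$. Let $\kappa$ be the centre of $\Sigma$. Put $\pi_\ell=(1-\rho)^{n-\kappa}$ for odd $\ell$, and $\pi_\ell=(1-\rho)^\kappa$ for even $\ell$.

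**The tree.** The root has depth $0$. Each node of depth $\ell<H$ independently has a Poisson number of children, with mean $\lambda_\ell/\pi_{\ell+1}$. Only the nodes of depth $H$ are called *leaves*. Each non-root node $v$ receives an independent $\rho$-random set $T_v\subseteq[n]$. Let $\mathcal T$ denote the tree together with these sets.

A node $v$ of depth $\ell\ge1$ is *open at $x$* if $x_i=b_\ell$ for all $i\in T_v$. It is *active at $x$* if it and all its non-root ancestors are open at $x$. Let $\mathcal A(x)$ be the set of active non-root nodes.

For fixed $x\in\Sigma$, a node of depth $\ell$ is open with probability between $\pi_\ell e^{-\eta}$ and $\pi_\ell e^{\eta}$. So the number of open children of a node of depth $\ell<H$ is Poisson with mean
$$\lambda_\ell e^{\theta_\ell},\qquad\text{where }\theta_\ell=\theta_\ell(x)\in[-\eta,\eta].\tag4$$

**Evaluation.** A *labelling* $h$ gives a bit to each leaf. In a *random labelling* these bits are independent, and each equals $1$ with probability $1/e$.

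For a leaf $v$, put $V_v(x)=h(v)$. For any other node $v$, put $V_v(x)=1$ if no child $u$ that is open at $x$ has $V_u(x)=1$, and put $V_v(x)=0$ otherwise. Define
$$f_h(x)=\begin{cases}0&|x|<\kappa-w,\\ 1-V_{\rm root}(x)&x\in\Sigma,\\ 1&|x|>\kappa+w.\end{cases}$$
For $x\in\Sigma$, the value $f_h(x)$ is determined by $\mathcal A(x)$ and the labels of the leaves in $\mathcal A(x)$.

Being open is an increasing function of $x$ at odd depths and a decreasing one at even depths. By induction from the leaves, $V_v$ is non-decreasing at odd depths and non-increasing at even depths. Hence every $f_h$ is monotone.

**The two functions.** Independently draw $\mathcal T$, a uniformly random $m$-element set $S\subseteq[n]$, and random labellings $h$ and $h_z$ for $z\in\{0,1\}^m$ (the labellings being independent given $\mathcal T$). Put
$$f=f_h,\qquad g(x)=f_{h_{x_S}}(x),$$
where $x_S$ is the restriction of $x$ to $S$. Part 1 of Proposition 4 is immediate.

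### 3.2 The function $g$ is far from monotone

We first show that, even when the tree is known, the value at a point is almost a fair coin.

**Lemma 5.** Fix $x\in\Sigma$ and let $\phi=\Pr_h[f_h(x)=0\mid\mathcal T]$. Then $\mathbb E(\phi-\frac12)^2\le\gamma$.

*Proof.* Evaluate the same tree at $x$ with two independent random labellings, obtaining values $V$ and $V'$. For a node of depth $\ell$, define $\alpha_\ell$ and $u_\ell$ by
$$\Pr[V=1]=e^{-\alpha_\ell},\qquad u_\ell=\Pr[V'=0\mid V=1].$$
The probabilities are over the subtree below the node and both labellings. We have $\alpha_H=1$ and $u_H=1-1/e$.

For $\ell<H$, classify the open children by their pair $(V,V')$. The four counts are independent Poisson variables. The number with $V=1$ has mean $\lambda_\ell e^{\theta_\ell}e^{-\alpha_{\ell+1}}$, and this mean must equal $\alpha_\ell$. By symmetry between the labellings, the number with $(V,V')=(0,1)$ has mean $\alpha_\ell u_{\ell+1}$. Therefore
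$$\alpha_\ell=a_\ell\exp(\theta_\ell+a_{\ell+1}-\alpha_{\ell+1}),\qquad u_\ell=1-e^{-\alpha_\ell u_{\ell+1}}.\tag5$$

Let $\xi_\ell=|\ln(\alpha_\ell/a_\ell)|$. Then $\xi_H=0$ and
$$\xi_\ell\le\eta+a_{\ell+1}(e^{\xi_{\ell+1}}-1).$$
We have $(2\eta H)^2\le\eta$, and $e^\xi-1\le\xi+\xi^2$ for $\xi\in[0,1]$. Downward induction gives
$$\xi_\ell\le2\eta(H-\ell)\le\frac1{2H}\qquad(1\le\ell\le H).$$
One more step gives $\xi_0\le\eta+KH\cdot4\eta H\le\gamma$.

Next apply $1-e^{-t}\ge t/(1+t)$ to (5). For $2\le\ell<H$ this yields
$$\frac1{u_\ell}\le1+\frac{e^{1/(2H)}}{u_{\ell+1}}.$$
So $1/u_2\le e^{1/2}(H-2+1/u_H)\le2H$. Since $\alpha_1\ge KH/2$, we obtain $u_1\ge1-e^{-K/4}=1-\gamma$.

At the root, $\mathbb E\phi=e^{-\alpha_0}$ and $\mathbb E\phi^2=\Pr[V=V'=1]=e^{-\alpha_0}e^{-\alpha_0u_1}$. Hence
$$\operatorname{Var}\phi=e^{-\alpha_0}(e^{-\alpha_0u_1}-e^{-\alpha_0})\le\alpha_0e^{-\alpha_0}\gamma\le\gamma/2.$$
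Also $|\mathbb E\phi-\frac12|\le|\alpha_0-\ln2|\le2\gamma$. The lemma follows because $\gamma/2+4\gamma^2\le\gamma$. ∎

*Proof of Proposition 4, part 2.* An *$S$-cube* is a set of $2^m$ points obtained by fixing all coordinates outside $S$. Let $x^\circ$ be $x$ with the coordinates in $S$ set to $0$, and define
$$\tilde g(x)=f_{h_{x_S}}(x^\circ).$$

The functions $g$ and $\tilde g$ agree on each $S$-cube on which every $f_{h_z}$ is constant. The $S$-cubes on which a given $f_{h_z}$ is not constant have total measure at most $2^m\sum_{i\in S}\mathrm{Inf}_i(f_{h_z})$. Since $f_{h_z}$ is monotone and independent of $S$, (F2) gives
$$\mathbb E\,\mu\{g\ne\tilde g\}\le4^mm/\sqrt n.$$

Now fix $S$ and an $S$-cube contained in $\Sigma$. Given $\mathcal T$, the $2^m$ values of $\tilde g$ on this cube are independent and identically distributed. By Lemma 5, applied at the bottom point of the cube, they can be coupled with independent fair bits so that the expected fraction of disagreements is at most $\sqrt\gamma$. The restriction of $\tilde g$ to the cube thus has expected relative distance at least $\frac12-\gamma-\sqrt\gamma$ from monotone.

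The $S$-cubes contained in $\Sigma$ cover all of $\Sigma$ except for points in at most $2m$ levels. A monotone function is monotone on each $S$-cube. So by (F3),
$$\mathbb E\,\mathrm{dist}_\Sigma(g)\ge\Big(\frac12-2\sqrt\gamma\Big)\mu(\Sigma)-\frac{(4^m+1)m}{\sqrt n}\ge\Big(\frac12-3\sqrt\gamma\Big)\mu(\Sigma),$$
provided $w_0$ and $n_0$ are large enough.

Finally, $3\sqrt\gamma=\delta/100$. Apply Markov's inequality to the non-negative variable $\mu(\Sigma)/2-\mathrm{dist}_\Sigma(g)$. ∎

### 3.3 Indistinguishability

Let $\Lambda_\ell=\prod_{j<\ell}(4\lambda_j)$ and $M=Hn\Lambda_H$. Then $1=\Lambda_0\le\dots\le\Lambda_H=e^{O(H)}$, so $M=n^{O(1)}$.

**Lemma 6.** With probability $1-o(1)$, every $x\in\Sigma$ has $|\mathcal A(x)|\le M$.

*Proof.* Fix $x\in\Sigma$. Let $Z_\ell$ be the number of active nodes of depth $\ell$, with $Z_0=1$. By (4), given $Z_\ell$, the variable $Z_{\ell+1}$ is Poisson with mean at most $2\lambda_\ell Z_\ell$. For $s\in[0,1]$ we have $e^s-1\le2s$, and so
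$$\mathbb Ee^{sZ_{\ell+1}}\le\mathbb Ee^{4\lambda_\ell sZ_\ell}.$$
By induction, $\mathbb Ee^{Z_\ell/\Lambda_\ell}\le e$. Hence $\Pr[Z_\ell>n\Lambda_H]\le e^{1-n}$. A union bound over $x$ and $\ell$ gives failure probability at most $H2^ne^{1-n}=o(1)$. ∎

By averaging, it suffices to prove part 3 for a deterministic algorithm making exactly $q\le n$ queries, all in $\Sigma$. Run it on $f$, and let $x^1,\dots,x^q$ be its queries. For each non-root node $v$, put
$$P_v=\{t:v\in\mathcal A(x^t)\}.$$
Set $\Delta=(w/\eta)\ln(n^3M)$. Then $2w\le\Delta=O(w\log^3n)$.

**Lemma 7.** With probability $1-o(1)$, every nonempty $P_v$ is $b_\ell$-slow, where $\ell$ is the depth of $v$.

*Proof.* Condition on the shape of the tree and on $h$, so that only the independent sets $T_v$ are random. Fix $t$, and condition further on a value of the history
$$(\mathcal A(x^1),\dots,\mathcal A(x^{t-1})).$$
The history determines the first $t-1$ answers, and hence the points $x^1,\dots,x^t$.

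The event that this history occurs has the following form. For each $s<t$ and each node $v$ whose parent is the root or lies in $\mathcal A(x^s)$, it prescribes whether $v$ is open at $x^s$. Each of these conditions involves a single set $T_v$.

Let $v$ be a node of depth $\ell$ that appears in the history, and put
$$A=\{i:x^s_i=b_\ell\text{ for all }s\in P_v\text{ with }s<t\},\qquad B=\{i\in A:x^t_i\ne b_\ell\}.$$
The conditions that $v$ was open say exactly that $T_v\subseteq A$. Each condition that $v$ was not open says that $T_v$ meets a fixed set. So $T_v$ is distributed as a $\rho$-random subset of $A$ conditioned on an increasing event.

For $v$ to be active at $x^t$, the decreasing event $T_v\cap B=\emptyset$ must hold. If $|B|>\Delta$, then by (F1) this event has conditional probability at most
$$(1-\rho)^\Delta=\frac1{n^3M}.$$

Slowness fails at time $t$ only if some node appearing in the history has $|B|>\Delta$ and is active at $x^t$. If all sets in the history have size at most $M$, this has conditional probability at most $qM/(n^3M)\le n^{-2}$. Sum over $t\le n$ and add the failure probability of Lemma 6. ∎

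*Proof of Proposition 4, part 3.* Let $D$ be the union of $\mathrm{Flip}(P_v)$ over all leaves $v$ with $P_v\ne\emptyset$. On the event of Lemma 7, the sets $P_u$ along the path to any such leaf form an alternating chain. The weights of the queries differ by at most $2w\le\Delta$. So Lemma 3 shows that, with probability $1-o(1)$,
$$|D|=O(qw\log^4n).\tag6$$

Fix $\mathcal T$ and $S$. Call a transcript of the algorithm *clean* if any two of its queries that activate a common leaf agree on $S$.

Consider a fixed clean transcript. For each leaf $v$ that it activates, all the queries activating $v$ have the same restriction $z(v)$ to $S$. On these queries, $g$ is computed from the bits $h_{z(v)}(v)$ exactly as $f$ is computed from the bits $h(v)$. The two families of bits have the same distribution. So the transcript has the same probability under $f$ and under $g$.

Averaging over $\mathcal T$ and $S$, the two acceptance probabilities differ by at most the probability that the transcript on $f$ is not clean. That is the event $S\cap D\ne\emptyset$. In the run on $f$, the set $S$ is independent of $D$. By (6), the event has probability at most
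$$o(1)+O\big(mqw\log^4n/n\big).$$
This is at most $0.01$ when $c$ is small enough and $n_0$ is large enough. ∎

## 4. Proof of Theorem 1

For constant $\varepsilon$, one slab of half-width $O(\sqrt n)$ suffices. For smaller $\varepsilon$ we use narrow slabs and incomparable copies. Similar devices are used, for example, in [N].

Put $\delta=(\frac12-\varepsilon^*)/2$. Implied constants below depend only on $\varepsilon^*$. For an integer $0\le k\le n/2$, a *cell* is a set $Z=\{y\}\times\Sigma$, where $y\in\{0,1\}^k$ and $\Sigma\subseteq\{0,1\}^{n-k}$ is a slab of half-width $w\ge w_0$. Two cells are *incomparable* if no point of one is comparable to a point of the other.

**Lemma 8.** Let $Z_1,\dots,Z_N$ be pairwise incomparable cells with $(\frac12-\delta)\mu(Z_j)\ge\varepsilon$ for all $j$. There is a random monotone function $F$ on which every $\varepsilon$-tester makes, in expectation, $\Omega(n/(w\log^4n))$ queries in each $Z_j$.

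*Proof.* Take independent pairs $(f_j,g_j)$ from Proposition 4, in dimension $n-k$, for the slabs of the cells. Let $Z=\bigcup_jZ_j$. On $Z_j$, put $F(y,x)=f_j(x)$. Outside $Z$, let $F$ equal $1$ exactly at the points that lie above some point of $Z$.

To see that $F$ is monotone, suppose $u\preceq v$ and $F(u)=1$. Then $z\preceq u$ for some $z\in Z$. If $v\notin Z$, then $F(v)=1$ by definition. If $v\in Z_j$, incomparability forces $z\in Z_j$. Then $u$ lies between two points of $Z_j$, so $u\in Z_j$, and $F(v)=1$ because $f_j$ is monotone.

Let $F_j$ be $F$ with $f_j$ replaced by $g_j$. It is $\varepsilon$-far from monotone with probability at least $0.99$. So the tester accepts $F_j$ with probability at most $\frac13+0.01$.

Modify the tester to reject as soon as it attempts to exceed, inside $Z_j$, the query bound of Proposition 4. Queries outside $Z_j$ can be simulated without access to $f_j$ or $g_j$. By part 3 of the proposition, the modified tester accepts $F$ with probability at most $\frac13+0.02$. The original tester accepts $F$ with probability at least $\frac23$. It therefore exceeds the bound with probability at least $0.3$. ∎

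The query distribution of a non-adaptive tester does not depend on the input. For such a tester we may apply Lemma 8 to one cell at a time, and add the bounds over any family of *disjoint* cells.

Let $\beta=4\varepsilon\sqrt n/c_0$. Since $\delta\le1/4$, every cell of measure at least $4\varepsilon$ satisfies the measure condition of Lemma 8.

**Case 1: $\beta>\sqrt n$.** Here $\varepsilon>c_0/4$. Take $k=0$ and one slab with $w=O(\sqrt n)$ and $\mu(\Sigma)\ge1-\delta$. Then $(\frac12-\delta)\mu(\Sigma)\ge\varepsilon^*$. Lemma 8 gives $\Omega(\sqrt n/\log^4n)$, which proves both bounds.

**Case 2: $1\le\beta\le\sqrt n$.** Take $k=0$ and $w=\max\{w_0,\lceil\beta\rceil\}=O(\varepsilon\sqrt n)$. By (F3), every slab of this half-width has measure at least $4\varepsilon$. One slab gives $Q=\Omega(\sqrt n/(\varepsilon\log^4n))$. There are $\Omega(\sqrt n/w)=\Omega(1/\varepsilon)$ disjoint such slabs, so $Q_{\rm na}=\Omega(\sqrt n/(\varepsilon^2\log^4n))$.

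**Case 3: $\beta<1$.** Take $w=w_0$ and $k=\lfloor\log(1/\beta)\rfloor$. We have $k\le n/2$ because $\beta\ge\varepsilon\ge2^{-n/2}$. Every cell has measure at least $2^{-k}c_0/\sqrt n\ge4\varepsilon$. There are $\Omega(2^k\sqrt n)=\Omega(1/\varepsilon)$ disjoint cells, so $Q_{\rm na}=\Omega(n/(\varepsilon\log^4n))$.

For the adaptive bound, Chebyshev's inequality shows that at least $\frac34$ of the strings $y\in\{0,1\}^k$ satisfy $\big||y|-k/2\big|\le\sqrt k$. Among them, keep those whose weight lies in the most frequent residue class modulo $2w+1$. For each kept $y$, take the cell whose slab has centre $\lfloor n/2\rfloor-|y|$. This centre is within $2\sqrt{n-k}$ of $(n-k)/2$, as required.

All points of these cells have total weight within $w$ of $\lfloor n/2\rfloor$. If $(y,x)\preceq(y',x')$ are two such points, then $0\le|y'|-|y|\le2w$, and the residue condition forces $y=y'$. We thus have $\Omega(2^k)=\Omega(1/(\varepsilon\sqrt n))$ pairwise incomparable cells. Lemma 8 gives $Q=\Omega(\sqrt n/(\varepsilon\log^4n))$. ∎

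## 5. Proof of Theorem 2

An edge $x\prec y$ of the cube is *violated* if $f(x)>f(y)$. We use the robust directed Talagrand inequality of [KMS], in the form without logarithmic loss due to Pallavoor, Raskhodnikova and Waingarten [PRW]. It is also stated in [BKR, Theorem 1.2].

**Theorem A.** There is an absolute constant $c_*\in(0,1]$ with the following property. Let $f$ be $\varepsilon$-far from monotone. Assign each violated edge to one of its endpoints in any way, and let $\deg(x)$ be the number of edges assigned to $x$. Then $\mathbb E_x\sqrt{\deg(x)}\ge c_*\varepsilon$.

### 5.1 The tester

Let $J=\lceil\log(2\sqrt n)\rceil$, and put $p_j=2^{-j}/\sqrt n$ for $0\le j\le J$. Note that $p_J\le1/(2n)$.

A *$j$-probe at $x$* draws a $p_j$-random set $R\subseteq[n]$. It queries $x$ and the points $x^+$ and $x^-$ obtained by setting the coordinates in $R$ to $1$ and to $0$, respectively. The probe is *unstable* if the three values are not all equal. It is *violating* if $f(x^-)>f(x)$ or $f(x)>f(x^+)$. Let $\nu_j(x)$ and $\tau_j(x)$ be the probabilities that it is unstable and violating, respectively.

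A *$j$-trial* draws a uniform $x$ and makes one $j$-probe at $x$. If $j\ge1$, it also makes one $(j-1)$-probe at $x$. If that probe is unstable, it makes $2^j$ *extra* $j$-probes at $x$. All probes use fresh randomness.

For a large absolute constant $C$, put
$$\omega_j=\min\Big\{1,\frac{2^{-j/2}}\varepsilon\Big\}+\frac1{\sqrt{np_j}},\qquad N_j=\Big\lceil\frac{C\omega_j\sqrt n}\varepsilon\Big\rceil.$$

The tester proceeds as follows.

1. For each $j$, make $3\cdot2^j$ separate $j$-probes at independent uniform points.
2. For each $j$, run $N_j$ independent $j$-trials. If these would require more than $100\sum_jN_j$ extra probes in total, omit all extra probes.
3. Reject if and only if some probe was violating.

A monotone function is never rejected. Only the extra probes depend on earlier answers, so two batches suffice.

We have $\sum_j2^j=O(\sqrt n)$. The second terms of the $\omega_j$ form a geometric series with sum $O(1)$, and the first terms sum to $O(\log\min\{1/\varepsilon,n\})$. This gives the stated query bound.

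### 5.2 Soundness

Let $f$ be $\varepsilon$-far from monotone. If $\mathbb E_x\tau_j(x)\ge2^{-j}$ for some $j$, step 1 finds a violation with probability at least $1-e^{-3}$. So assume that $\mathbb E_x\tau_j(x)<2^{-j}$ for every $j$.

**Unstable probes are rare.** For uniform $x$, the bits of $x^+$ are independent with mean $(1+p_j)/2$. The relative entropy of this law with respect to $\mu$ is at most $np_j^2$. By Pinsker's inequality, $|\mathbb Ef(x^+)-\mathbb Ef(x)|\le2^{-j}$. Hence
$$\Pr[f(x^+)\ne f(x)]\le2\Pr[f(x)>f(x^+)]+2^{-j}.$$
The symmetric bound holds for $x^-$, and the two kinds of violation are disjoint events. Therefore
$$\mathbb E_x\nu_j(x)\le2\,\mathbb E_x\tau_j(x)+2\cdot2^{-j}\le4\cdot2^{-j}.\tag7$$

By (7), a trial requires at most $8$ extra probes in expectation. So the cap in step 2 is exceeded with probability at most $0.08$. It remains to show that step 2, without the cap, finds a violation with probability at least $1-e^{-3}$.

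**Assigning the edges.** Let $k(x)$ be the least $k\ge0$ such that $\nu_j(x)\le\frac12$ for all $k\le j\le J$. We have $k(x)\le J$, because $\nu_J(x)\le np_J\le\frac12$. If $k(x)=k\ge1$, then $\nu_{k-1}(x)>\frac12$. So (7) gives, for all $k\ge0$,
$$\mu\{x:k(x)=k\}\le16\cdot2^{-k}.\tag8$$

Assign each violated edge to the endpoint with the larger value of $k(\cdot)$, breaking ties arbitrarily. We claim that
$$\tau_j(x)\ge\tfrac18\min\{1,p_j\deg(x)\}\qquad\text{for }k(x)\le j\le J.\tag9$$

Suppose $\deg(x)\ge1$ and $f(x)=1$; the case $f(x)=0$ is symmetric. Let $I$ be the set of directions of the edges assigned to $x$. For $i\in I$, the upper neighbour $y=x\oplus e_i$ has $f(y)=0$ and $\nu_j(y)\le\frac12$. Conditioned on $i\in R$, the point $x^+$ is distributed as $y^+$. So, under this conditioning, $f(x^+)=0$ with probability at least $\frac12$.

Let $X=|R\cap I|$ and $t=p_j\deg(x)$. By Cauchy–Schwarz,
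$$t/2\le\mathbb E\big[X\,\mathbf 1_{f(x^+)=0}\big]\le\sqrt{(t+t^2)\,\tau_j(x)}.$$
Thus $\tau_j(x)\ge t/(4+4t)$, which implies (9).

**Useful points.** Put $c_1=c_*/110$. Call $x$ *useful* if $\sqrt{\deg(x)}\ge c_1\varepsilon2^{k(x)/2}$. By (8), the other points contribute at most $16c_1\varepsilon\sum_{k\ge0}2^{-k/2}\le c_*\varepsilon/2$ to $\mathbb E\sqrt{\deg(x)}$. So Theorem A gives
$$\mathbb E_x\big[\sqrt{\deg(x)}\ \mathbf 1_{x\text{ useful}}\big]\ge c_*\varepsilon/2.\tag{10}$$

Let $\sigma_j(x)$ be the probability that a $j$-trial finds a violation, given that it draws $x$. We claim that every useful $x$ satisfies
$$\sum_j\omega_j\sigma_j(x)\ge\frac{c_1}{32}\sqrt{\frac{\deg(x)}n}.\tag{11}$$
Write $d=\deg(x)$ and $k=k(x)$, so that $1\le d\le n$.

*Suppose $p_kd\ge1$.* Since $p_Jd\le\frac12$, some $j\ge k$ has $1\le p_jd<2$. For this $j$, (9) gives $\sigma_j(x)\ge\frac18$, and $\omega_j\ge\sqrt{d/(2n)}$. This implies (11).

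*Suppose $p_kd<1$.* If $k\ge1$, a $k$-trial at $x$ makes its $2^k$ extra probes with probability $\nu_{k-1}(x)>\frac12$. If $k=0$, it always makes $2^0=1$ probe. In both cases (9) gives
$$\sigma_k(x)\ge\tfrac12\big(1-e^{-d/(8\sqrt n)}\big)\ge\tfrac1{32}\min\{1,d/\sqrt n\}.$$
If $d\ge\sqrt n$, then (11) follows from $\omega_k\ge(np_k)^{-1/2}>\sqrt{d/n}$. If $d<\sqrt n$, it follows from $\omega_k\ge\min\{1,2^{-k/2}/\varepsilon\}\ge c_1/\sqrt d$, which holds because $x$ is useful.

**Conclusion.** By (10) and (11),
$$\sum_jN_j\,\mathbb E_x\sigma_j(x)\ \ge\ \frac{C\sqrt n}\varepsilon\cdot\frac{c_1}{32\sqrt n}\cdot\frac{c_*\varepsilon}2\ \ge\ 3$$
for $C=192/(c_1c_*)$. Without the cap the trials are independent, so they all fail with probability at most $e^{-3}$. The tester therefore rejects with probability at least $1-e^{-3}-0.08>2/3$. ∎
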